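# Kac–Moody cones and convex bodies in the effective cone of the moduli space of pointed rational curves

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The nef cone of a projective variety is never far from being algebraic. By a theorem of Campana and Peternell [CP], its boundary lies in a countable union of algebraic hypersurfaces. On a surface, Zariski decomposition gives the same conclusion for the closed cone of effective divisors $\mathrm{NE}^1$. In higher dimension much less is known about the shapes this cone can take. The basic non-polyhedral examples of Mukai [Muk] and of Cantat and Oguiso [CO] are still governed by a Lorentzian quadratic form.

The moduli spaces $\overline M_{0,n}$ are a standard test case. Hassett and Tschinkel [HT] showed that $\mathrm{NE}^1(\overline M_{0,6})$ is generated by the boundary and fifteen further divisors. For larger $n$ the cone is not polyhedral. This was proved for $n\ge10$ by Castravet, Laface, Tevelev and Ugaglia [CLTU], for $n\ge 8$ by Mullane [Mul], and for $n=7$ by Braun [Br]. Using a K3 surface, Braun also found a plane section whose boundary meets a conic in a Cantor set. Fulton's conjecture on the cone of curves likewise fails for large $n$ [Al]. One is left with the question of which shapes do occur. It also matters in arithmetic, where the predicted asymptotics for points of bounded height are read off from the boundary of the effective cone (see [HT, §1]).

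Our main result (Theorem 5.1) says that, for large $n$, each of the following is the intersection of $\mathrm{NE}^1(\overline M_{0,n})$ with a rational linear subspace:

* the closed imaginary cone of an arbitrary Kac–Moody algebra, and its closed Tits cone in indecomposable indefinite type, with no assumption of symmetrizability or on the signature;
* the cone over any compact convex plane set that is semialgebraic over $\mathbb Q$;
* the cone over any smooth, positively curved algebraic convex body defined over $\mathbb Q$, in any dimension.

It follows that a plane section can be bounded by a strictly convex curve containing no algebraic arc, and that the extremal rays of a section can form a Menger curve. We also obtain a smooth rational threefold for which an open part of the boundary of the whole effective cone is nowhere algebraic. So the theorem of Campana and Peternell has no analogue for effective divisors.

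The proof computes a section of the effective cone of a weighted blow-up of $(\mathbb P^1)^r$ attached to a generalized Cartan matrix, and then moves it to $\overline M_{0,n}$. The birational maps we use are modelled on the Weyl group actions of [NY], [KNY] and [IIO], and on the description of mutations by elementary transformations in [GHK]. The passage to $\overline M_{0,n}$ is inspired by the reduction to blown-up toric varieties in [CT] and [CLTU]. The semialgebraic statements also rely on a theorem of Scheiderer [Sch].

These results fall short of a classification of all sections. In particular, we do not treat general semialgebraic bodies of dimension at least three. Our sections of $\mathrm{NE}^1(\overline M_{0,n})$ lie in proper faces, and we make no attempt to keep $n$ small.

## 2 Generalities on effective cones

We work over $\mathbb C$. A cone $C$ is a *section* of a cone $C'$ if $C=\phi^{-1}(C')$ for a linear map $\phi$ defined over $\mathbb Q$. If $C$ contains no line, then $\phi$ is injective and identifies $C$ with the intersection of $C'$ and a rational subspace.

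All valuations are divisorial or trivial. Let $R$ be a finitely generated domain and $v=(v_1,\dots,v_k)$ a list of valuations of its fraction field. Consider sequences of pairs $(s,m)$ with $0\ne s\in R$ and $m\to\infty$. Such a sequence *represents* $c\in\mathbb R^k$ if
$$v_j(s)\ge mc_j-o(m),\qquad j=1,\dots,k.$$
We call $c_j$ the *threshold* of $v_j$. The represented vectors form a closed convex cone $\mathcal E(R,v)$.

**Lemma 2.1.** *Let $X$ be smooth and projective, and let $U=\operatorname{Spec}R$ be an open subset with $\operatorname{Pic}U=0$. Let $E_j$ be the components of $X\setminus U$. Then $-\sum c_jE_j\in\mathrm{NE}^1(X)$ if and only if $c\in\mathcal E(R,(\operatorname{ord}_{E_j}))$.*

*Proof.* The $E_j$ generate $\operatorname{Pic}X$, so numerical and $\mathbb Q$-linear equivalence agree. The sections of $-\sum c_jE_j$ are the $s\in R$ with $\operatorname{ord}_{E_j}s\ge c_j$. Now take closures. $\square$

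**Lemma 2.2.** *Let a torus $S$ act on the fraction field of $R$. Suppose that each $s$ in a sequence $(s,m)$ is a sum of eigenvectors whose weights are within $o(m)$ of one another. Then for any fixed valuation $v$, every eigencomponent $s'$ of $s$ satisfies $v(s')\ge v(s)-o(m)$.*

*Proof.* A derivation $\theta$ has a pole of finite order along a given divisor. Hence $v(\theta g)\ge v(g)-C$ with $C$ independent of $g$. Up to a scalar, $s'$ is obtained from $s$ by applying $o(m)$ operators $\theta-a$, with $a\in\mathbb Z$ and $\theta$ in a fixed integral basis of $\operatorname{Lie}S$. $\square$

A valuation of $\mathbb C(x_1,\dots,x_r)$ is *elementary* if it is monomial in coordinates $x_k-a_k$, $a_k\in\mathbb Q$, with integer weights, the weight being $1$ whenever $a_k\neq0$. Among these are the $2r$ *coordinate valuations*, the orders along $x_k=0$ and $x_k=\infty$.

A cone is *elementary* if it is a section of some $\mathcal E(\mathbb C[x_1^{\pm1},\dots,x_r^{\pm1}],v)$, where $v$ is a list of elementary valuations that includes the coordinate valuations. A compact convex set $K\subset\mathbb R^p$ is *elementary* if the cone over $\{1\}\times K$ is.

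**Proposition 2.3.** *Rational polytopes are elementary. The class of elementary compact convex sets is closed under finite products, finite intersections, convex hulls of finite unions, and images under rational affine maps.*

*Proof.* A half-line is elementary: take one variable, with exponents confined to $[0,u]$. A product of two elementary cones is elementary: use disjoint sets of variables, and give each valuation weight zero on the variables of the other factor. Representing sequences can be multiplied, and conversely they are recovered by taking a coefficient. Passing to sections gives polytopes, products, intersections and graphs of affine maps.

Next we forget one coordinate. The argument is a form of Cutkosky's projective bundle construction [Cu]. Write points of the cone as $(u,t)$, with $u_0$ the homogenizing coordinate and $t$ the coordinate to be forgotten. The threshold of $v_j$ is $\phi_j(u)+\beta_jt$, and after rescaling $t$ we may assume $\beta_j\in\mathbb Z$.

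Adjoin a variable $z$, extend $v_j$ monomially by $v_j(z)=-\beta_j$, and give it the threshold $\phi_j(u)$. Add the coordinate valuations of the larger torus, with threshold $-Nu_0$ for a large constant $N$. If $(s,m)$ represents the old thresholds at $(u,t)$, then $(sz^{\lfloor mt\rfloor},m)$ represents the new ones at $u$. Conversely, given a sequence for the new thresholds, take the nonzero coefficient of some $z^l$ in each term. Along a subsequence $l/m$ tends to a limit $t$, and these coefficients represent the old thresholds at $(u,t)$.

Finally, the convex hull of $K\cup K'$ is an affine image of their join, and the cone over the join is the product of the two cones. $\square$

## 3 Geometry of $\overline M_{0,n}$

### 3.1 Coordinates and boundary divisors

Let $n=2r+2$ with $r\ge2$. Write the marked points as $0,\infty,z_1,z_1',\dots,z_r,z_r'$, and put
$$y_i=\frac{z_i}{z_i-z_i'}.$$
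A *face* of $\mathbb A^r$ is an affine subspace obtained by setting some of the $y_i$ equal to $0$ and some others equal to $1$.

**Lemma 3.1.** *Let $E$ be a boundary divisor and $f\in\mathbb C[y]$.*

1. *If $E$ separates $0$ from $\infty$, then $\operatorname{ord}_Ef$ is the multiplicity of $f$ along a face. On this face $y_i=0$ if $z_i$, but not $z_i'$, is on the side of $0$, and $y_i=1$ if the reverse holds. Every proper face arises in this way.*
2. *Otherwise, $-\operatorname{ord}_Ef$ is the total degree of $f$ in those $y_i$ for which $E$ separates both $z_i$ and $z_i'$ from $\{0,\infty\}$.*

*Proof.* We compute along an arc transverse to $E$ at a general point. In case (1), the points on the side of $0$ have the form $t\zeta$ and the others are constant, with general coefficients. In case (2), the points separated from $0,\infty$ have the form $1+t\zeta$.

In case (1), the specified $y_i$ or $1-y_i$ vanish to first order in $t$. In case (2), the specified $y_i$ have simple poles. In both cases the remaining $y_i$ tend to general values. The leading coefficients are independent, because different $i$ involve different marked points. $\square$

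Normalize $z_1=1$. Then
$$\mathcal O(M_{0,n})=\mathbb C[y,z_2^{\pm1},\dots,z_r^{\pm1}][\Delta^{-1}].$$
The prime factors of $\Delta$ are the $y_i$, the $1-y_i$, and the equations for the collision of two points from different pairs. The order along each of these factors is the order along a boundary divisor. The same holds for the orders along $z_i=0$ and $z_i=\infty$.

### 3.2 Linear subspaces

Let $\Lambda_1,\dots,\Lambda_k$ be nonzero subspaces of $V=\mathbb Q^p$. Let $\mathcal F$ be the cone of those $(d,c_1,\dots,c_k)$ for which there is a sequence $(f,m)$ of nonzero forms on $V_{\mathbb C}$ with
$$\deg f\le md+o(m),\qquad \operatorname{mult}_{\Lambda_j}f\ge mc_j-o(m).$$

**Proposition 3.2.** *The cone $\mathcal F$ is a section of $\mathrm{NE}^1(\overline M_{0,n})$ for all large $n$.*

*Proof.* Pull-back by a forgetful map preserves and reflects pseudoeffectivity, so it suffices to find one $n$.

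Let $\xi_1,\dots,\xi_r$ list each integer point of a large cube $[-N,N]^p$ twice. Let $q:\mathbb Q^r\to V$ send the $i$-th basis vector to $\xi_i$. Call a nonempty set $S$ of indices a *relation* if $\sum_{i\in S}\xi_i=0$. The indicator vectors $\mathbf 1_S$ of the relations span $\ker q$, since relations with at most three elements already express every $\xi_i$ through the standard basis of $V$. For large $N$ we can choose pairwise distinct sets $S_j$, with $|S_j|\le r-2$, such that $(\xi_i)_{i\in S_j}$ is a basis of $\Lambda_j$.

Using Lemma 3.1, assign thresholds $c_E$ to the boundary divisors:

* $c_E=d$ for one divisor giving the origin, and for one divisor giving each point $\mathbf 1_S$ with $S$ a relation;
* $c_E=c_j$ for one divisor giving the coordinate subspace $\mathbb Q^{S_j}$;
* $c_E=-d$ for the divisors of type (2) that involve at least one $y_i$;
* $c_E=0$ for all others.

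By Lemma 2.1, it suffices to show that $(c_E)$ is represented in $\mathcal O(M_{0,n})$ exactly when $(d,c)\in\mathcal F$.

Suppose that $(d,c)\in\mathcal F$. Multiplying by powers of a general linear form, we may assume $\deg f=md+o(m)$. The form $f\circ q$ has multiplicity $\deg f$ at every point of $\ker q$, and multiplicity $\operatorname{mult}_{\Lambda_j}f$ along $\mathbb Q^{S_j}$. So these forms represent $(c_E)$.

Conversely, let $(g,m)$ represent $(c_E)$. The prime factors of $\Delta$ have threshold zero. After multiplying by $\Delta^{o(m)}$ we therefore have $g\in\mathbb C[y,z^{\pm1}]$. The divisors $z_i=0,\infty$ also have threshold zero, so all exponents of the $z_i$ are $o(m)$. By Lemma 2.2, we may replace $g$ by one of its coefficients and assume $g\in\mathbb C[y]$.

Now $g$ has degree at most $md+o(m)$, and multiplicity at least $md-o(m)$ at the origin. By Lemma 2.2 again, we may assume it is homogeneous. For a relation $S$, the degree of $g(y+t\mathbf 1_S)$ in $t$ is
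$$\deg g-\operatorname{mult}_{\mathbf 1_S}g=o(m).$$
Differentiate in the directions $\mathbf 1_S$ for as long as the result is nonzero. This takes $o(m)$ steps, lowers multiplicities by $o(m)$, and produces a nonzero form $f\circ q$. Hence $(d,c)\in\mathcal F$. $\square$

### 3.3 Elementary cones

**Proposition 3.3.** *Every elementary cone is a section of $\mathrm{NE}^1(\overline M_{0,n})$ for all large $n$.*

*Proof.* We show that $\mathcal E(\mathbb C[x^{\pm1}],v)$ is a section of some $\mathcal F$. Let $N$ bound the absolute values of all the weights. Introduce variables $y_{kl},y'_{kl}$ for $1\le l\le N$, and put
$$Y_k=\prod_ly_{kl},\qquad Y_k'=\prod_ly'_{kl},\qquad x_k=Y_k/Y_k'.$$
Each $v_j$ is the restriction of the multiplicity along a rational affine subspace $\Lambda_j$, defined block by block. If $a_k=0$ and $x_k$ has weight $w$, set $|w|$ of the variables equal to zero, unprimed ones if $w>0$ and primed ones if $w<0$. If $a_k\ne0$, fix all variables of the block at nonzero rational values with $Y_k/Y_k'=a_k$. The initial forms of the $x_k-a_k$ then have the required degrees. They are algebraically independent, being nonconstant functions of disjoint sets of variables.

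Given $c$, let $l_k$ and $-u_k$ be the thresholds at $x_k=0$ and $x_k=\infty$, and put $d_k=u_k-l_k$. Let $P=\prod_kY_k^{-l_k}Y_k'^{\,u_k}$, a monomial with real exponents. Impose the following conditions on polynomials $f(y,y')$, each up to $o(m)$:
$$\deg f\le mN\sum_kd_k,\qquad \operatorname{mult}_{\{y_{kl}=y'_{kl'}=0\}}f\ge md_k,\qquad \operatorname{mult}_{\Lambda_j}f\ge m\big(c_j+\operatorname{mult}_{\Lambda_j}P\big).$$
The right-hand sides are linear in $c$. After homogenization, these conditions define a section of a cone $\mathcal F$.

If $(s,m)$ represents $c$, then $f=sP^m$ satisfies the conditions, once the exponents of $P^m$ are adjusted by $o(m)$ to make $f$ a polynomial.

Conversely, let $f$ satisfy them, and let $(e_{kl},e'_{kl})$ be the exponents of one of its monomials. Every pair $(l,l')$ belongs to a perfect matching of the primed and unprimed indices. So the first two conditions force $e_{kl}+e'_{kl'}=md_k+o(m)$ for all $k,l,l'$. Thus each monomial of $f$ equals $P^m$ times a monomial in $x$, up to exponents of size $o(m)$.

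Apply Lemma 2.2 to the torus $S=\ker\big((y,y')\mapsto x\big)$. An eigencomponent of $f$ is a Laurent polynomial $s(x)$ times a monomial whose exponents are within $o(m)$ of those of $P^m$. By the third condition, these $s$ represent $c$. $\square$

## 4 Analysis of blow-ups of $(\mathbb P^1)^r$

### 4.1 Cones attached to a Cartan matrix

Let $A=(a_{ij})$ be a generalized Cartan matrix of size $r$. That is, $a_{ii}=2$, the other entries are non-positive integers, and $a_{ij}=0$ if and only if $a_{ji}=0$. Put $b_{ij}=-a_{ij}$ for $i\neq j$ and $b_{ii}=0$.

Define involutions $\sigma_i$ of $\mathbb R^r\times\mathbb R^r$ by $\sigma_i(\lambda,d)=(\lambda',d')$, where
$$\lambda'_j=\lambda_j-a_{ji}\lambda_i,\qquad d'_j=d_j+\delta_{ij}\lambda_i.$$
Let $G$ be the group they generate, and set
$$\mathcal K(A)=\{(\lambda,d):\ d'\ge0\text{ for every }(\lambda',d')\in G\cdot(\lambda,d)\}.$$
This is a closed convex cone, and it contains no line.

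On $\lambda$, the group $G$ acts as the Weyl group $W$ acts on weights. The *Tits cone* is $T=W\cdot\mathbb R^r_{\ge0}$.

The subspace $\lambda=-Ad$ is invariant, and there $G$ acts on $d$ as $W$ acts on roots. The corresponding section of $\mathcal K(A)$ is
$$Z=\{d:\ wd\ge0\text{ for all }w\in W\}.$$
This is the *closed imaginary cone*, the closed convex cone spanned by the positive imaginary roots [K, §5.8].

### 4.2 Mutations

Fix nonzero rational numbers $a=(a_j^+,a_j^-)_{1\le j\le r}$. Call $a$ *general* if the ratios $q_j=a_j^+/a_j^-$ are multiplicatively independent. Let $v_j^\pm$ be the elementary valuation with
$$v_j^\pm(x_j-a_j^\pm)=1,\qquad v_j^\pm(x_k)=\pm b_{jk}\quad(k\ne j).$$
For $(\lambda,d)\in\mathbb Z^{2r}$, let $H_a(\lambda,d)$ be the space of Laurent polynomials $s$ such that

* the exponents of $x_k$ in $s$ lie in $[-d_k,d_k]$ for all $k$;
* $v_j^+(s)\ge-\lambda_j$ and $v_j^-(s)\ge-\lambda_j$ for all $j$.

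These are complete linear systems on a weighted blow-up of $(\mathbb P^1)^r$.

**Proposition 4.1.** *For each general $a$ and each $i$ there is a general $\tilde a$ with*
$$H_a(\lambda,d)\simeq H_{\tilde a}\big(\sigma_i(\lambda,d)\big)\quad\text{for all }(\lambda,d).$$

*Proof.* Put
$$\rho=\frac{x_i-a_i^+}{x_i-a_i^-},\qquad \Psi=\frac{(x_i-a_i^+)(x_i-a_i^-)}{x_i},\qquad \tilde x_k=x_k\rho^{-b_{ik}}.$$
Then $\tilde x_i=x_i$, and $\mathbb C[x^{\pm1},\Psi^{-1}]=\mathbb C[\tilde x^{\pm1},\Psi^{-1}]$. Define
$$\tilde a_i^\pm=a_i^\mp,\qquad \tilde a_j^+=a_j^+q_i^{-b_{ij}},\qquad\tilde a_j^-=a_j^-\quad(j\neq i).$$
The new ratios generate the same group as the old ones, so $\tilde a$ is general. Let $\tilde v_j^\pm$ be the valuations defined by $\tilde x$ and $\tilde a$.

We compare the old and new valuations. Recall that a valuation is monomial in a system of coordinates exactly when their initial forms are algebraically independent.

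*The index $i$.* We have $v_i^\pm(\rho)=\pm1$, so $v_i^\pm(\tilde x_k)=0$. Thus $v_i^\pm$ is the order along $\tilde x_i=a_i^\pm$ in the new torus. Likewise, the order along $x_i=a_i^\pm$ in the old torus gives $\tilde x_k$ the weight $\mp b_{ik}$, and equals $\tilde v_i^\mp$.

*Coordinate valuations.* For these, $\rho$ is a unit whose residue is constant or a function of $x_i$. So they are the same for $x$ and for $\tilde x$.

*An index $j\ne i$ with $b_{ji}=0$.* Then $b_{ij}=0$, so $\tilde x_j=x_j$. The other coordinates are multiplied by functions of $x_i$, and $v_j^\pm$ is trivial on $\mathbb C(x_i)$. Hence $\tilde v_j^\pm=v_j^\pm$.

*An index $j$ with $b_{ji}>0$.* Along $v_j^+$ we have $x_i\to0$ and $\rho\to q_i$. So the initial form of $\tilde x_k$, for $k\neq j$, is a constant multiple of that of $x_k$. Moreover
$$\tilde x_j-\tilde a_j^+=\rho^{-b_{ij}}(x_j-a_j^+)+a_j^+\big(\rho^{-b_{ij}}-q_i^{-b_{ij}}\big).$$
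The last term is a function of $x_i$ alone, of valuation at least $b_{ji}\ge1$. So $\tilde x_j-\tilde a_j^+$ has valuation $1$, and its initial form is independent of the others. Hence $\tilde v_j^+=v_j^+$. The same argument, with $x_i\to\infty$ and $\rho\to1$, gives $\tilde v_j^-=v_j^-$.

Now put $\tilde s=s\Psi^{\lambda_i}$. The conditions on $s$ translate as follows.

| Condition on $s$ | Condition on $\tilde s$ |
|---|---|
| $v_i^\pm(s)\ge-\lambda_i$ | regular along $\tilde x_i=a_i^\pm$ |
| regular along $x_i=a_i^\pm$ | $\tilde v_i^\mp(\tilde s)\ge\lambda_i$ |
| $v_j^\pm(s)\ge-\lambda_j$, $j\ne i$ | $\tilde v_j^\pm(\tilde s)\ge-\lambda_j-b_{ji}\lambda_i$ |
| poles of order $\le d_k$ at $x_k=0,\infty$ | poles of order $\le d_k+\delta_{ik}\lambda_i$ at $\tilde x_k=0,\infty$ |

The third row uses $v_j^\pm(\Psi)=-b_{ji}$. Inside the common ring $\mathbb C[x^{\pm1},\Psi^{-1}]$, the two columns define the two spaces in the statement. $\square$

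### 4.3 The effective classes

**Proposition 4.2.** *Let $a$ be general. For integral $(\lambda,d)$, we have $H_a(\lambda,d)\ne0$ if and only if $(\lambda,d)\in\mathcal K(A)$. The cone $\mathcal K(A)$ is elementary, and it is the closure of $G\cdot\mathbb R^{2r}_{\geq0}$.*

*Proof.* If $H_a(\lambda,d)\neq0$, then $d\ge0$. Applying Proposition 4.1 along an arbitrary word in the $\sigma_i$ shows that $(\lambda,d)\in\mathcal K(A)$. When $\lambda,d\ge0$, the space contains $1$. In particular, $\mathcal K(A)$ contains $\mathbb R^{2r}_{\ge0}$.

Let $(\lambda,d)$ be an integral point of $\mathcal K(A)$. If some $\lambda_i<0$, then $\sigma_i$ lowers the non-negative integer $\sum d_j$. After finitely many such steps we reach a point with $\lambda,d\ge0$. So $H_a(\lambda,d)\ne0$, by Proposition 4.1.

The convex cone $\mathcal K(A)$ has interior points, so its rational points are dense. This gives the description as a closure. It also shows that $\mathcal K(A)$ is the section of $\mathcal E(\mathbb C[x^{\pm1}],v)$ with thresholds $-\lambda_j$ for $v_j^\pm$ and $-d_k$ for the two coordinate valuations of $x_k$. $\square$

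**Proposition 4.3.** *The cone $Z$ is elementary. If $A$ is indecomposable of indefinite type, there is a rational linear form $\gamma$ with*
$$\overline T=\{\lambda:\ (\lambda,\gamma(\lambda)\mathbf 1)\in\mathcal K(A)\},$$
*so $\overline T$ is elementary as well.*

*Proof.* The cone $Z$ is a section of $\mathcal K(A)$.

In indefinite type there are positive integers $u_j$ with $\sum_ju_ja_{ji}\le-1$ for all $i$ [K, Theorem 4.3]. Put $\gamma(\lambda)=\sum u_j\lambda_j$. Any $\lambda\in T$ can be moved into $\mathbb R^r_{\ge0}$ by reflecting repeatedly in negative coordinates [K, §3.12]. A reflection in $\lambda_i<0$ lowers $d_i$ by $|\lambda_i|$, and lowers $\gamma$ by at least $|\lambda_i|$. The final value of $\gamma$ is non-negative. So if we start from $d=\gamma(\lambda)\mathbf 1$, we end in $\mathbb R^{2r}_{\ge0}$.

This proves one inclusion. The other follows from the last assertion of Proposition 4.2. $\square$

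**Example 4.4.** Let $r=3$ and $b_{ij}=2$ for $i\ne j$. Identify a real binary quadratic form $Q$ with $d=(Q(1,0),Q(0,1),Q(1,1))$. The reflections are the identities
$$Q(u-v)=2Q(u)+2Q(v)-Q(u+v).$$
So the coordinates of the vectors $wd$ are the values of $Q$ at all primitive lattice vectors. Hence $Z$ is the cone of positive semidefinite $2\times2$ matrices, which is therefore elementary.

## 5 The effective cone of $\overline M_{0,n}$

Call a convex body in $\mathbb R^p$ an *algebraic oval* if its boundary has positive definite second fundamental form and, near each boundary point, the body is $\{g\le0\}$ for some $g\in\mathbb Q[x_1,\dots,x_p]$ with $dg\neq0$.

**Theorem 5.1.** *Each of the following cones is a section of $\mathrm{NE}^1(\overline M_{0,n})$ for all sufficiently large $n$:*

1. *the cone $\mathcal K(A)$ and the closed imaginary cone of any generalized Cartan matrix $A$, and its closed Tits cone if $A$ is indecomposable of indefinite type;*
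2. *the cone over any compact convex subset of $\mathbb R^2$ that is semialgebraic over $\mathbb Q$;*
3. *the cone over any algebraic oval.*

*The same holds for the cone over any set obtained from their bases by the operations of Proposition 2.3.*

### 5.1 Proof of the main theorem

By Proposition 3.3, it suffices to show that these cones are elementary. For (1) this was done in Section 4. For (2) and (3) we need two lemmas.

**Lemma 5.2.** *If $\alpha$ is a real algebraic number, then $\{\alpha\}\subset\mathbb R$ is elementary.*

*Proof.* Let $f$ be the minimal polynomial of $\alpha$. Let $Q$ be the quotient of the vector space $\mathbb R[x]$ by the multiples of $f^2$ and the affine functions. We claim that $Q$ is generated, as a convex cone, by the powers $(x-a)^k$ and $(b-x)^k$ with $k\ge2$ and rational $a<\alpha<b$.

Let $\varphi$ be a linear form on $Q$ that is non-negative on all these powers. Letting $a,b\to\alpha$, we find that $\varphi\big((x-\alpha)^k\big)=0$ for odd $k$. So $\varphi$ is invariant under $x\mapsto2\alpha-x$. On the other hand, $\varphi$ is a combination of values and first derivatives at the complex roots of $f$.

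Two distinct roots cannot have midpoint $\alpha$, as one sees by conjugating $\alpha$ to a vertex of the convex hull of the roots. Hence $\varphi$ involves only the value and the derivative at $\alpha$. Since it kills $1$ and $x$, it is zero. This proves the claim.

Some nontrivial non-negative rational combination of the powers therefore vanishes in $Q$. So there is a rational polynomial
$$F=\ell_0+\sum_jc_j\ell_j^{k_j},\qquad c_j>0,\quad k_j\ge2,$$
divisible by $f^2$. Here $\ell_0$ and the $\ell_j$ are affine, and the $\ell_j$ are positive on a compact rational interval $J$ around $\alpha$. On $J$ the function $F$ is strictly convex with a double zero at $\alpha$. Thus $\{x\in J:F(x)\le0\}=\{\alpha\}$.

For $\ell>0$, the inequality $t\ge\ell^k$ holds exactly when there are $t_0=1,t_1=\ell,t_2,\dots,t_k=t$ such that all the matrices
$$\begin{pmatrix}t_{i-1}&t_i\\ t_i&t_{i+1}\end{pmatrix}$$
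are positive semidefinite. All auxiliary variables can be confined to a box. Now apply Example 4.4 and Proposition 2.3. $\square$

It follows that the segment joining $\pm N(1,\alpha)$ is elementary. So in Proposition 2.3 we may also use affine equations and maps with real algebraic coefficients.

A *second-order lift* of $K\subset\mathbb R^p$ is a presentation $K=\pi(P)$, where $\pi$ is an affine map on an affine space $L$ and
$$P=\{y\in L:\ M_1(y),\dots,M_k(y)\text{ are positive semidefinite}\}.$$
Here the $M_j$ are symmetric matrices of size at most two whose entries are affine functions.

**Lemma 5.3.** *Let $K$ be compact, convex and semialgebraic over $\mathbb Q$. If $K$ has a second-order lift, then it is elementary.*

*Proof.* We may assume $K$ is nonempty. Choose a lift for which the sum of the sizes of the $M_j$ is minimal and, subject to this, $\dim L$ is minimal.

All the $M_j$ are positive definite at some point of $P$. Otherwise, by convexity, one of them would have a kernel vector common to all points of $P$. We could then shrink it after passing to an affine subspace of $L$.

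Suppose that $P$ is unbounded, and let $u\neq0$ be a recession direction. Since $K$ is compact, $\pi$ is constant along $u$. The derivative $M_j'$ of $M_j$ along $u$ is positive semidefinite. Restrict each quadratic form $M_j$ to $\ker M_j'$, and let $P'\supset P$ be the resulting set.

The points where all the restricted forms are positive definite are dense in $P'$, and each such point enters $P$ after a long enough translation along $u$. Since $K$ is closed, $\pi(P')=K$. Minimality forces all $M'_j=0$. But then we can divide $L$ by $\mathbb Ru$, which is a contradiction.

So $K$ has a lift with $P$ compact. The existence of such a lift of a given format is a first-order statement over $\mathbb Q$. By Tarski's theorem there is one with real algebraic coefficients. Now apply Example 4.4, Proposition 2.3 and Lemma 5.2. $\square$

Scheiderer [Sch] proved that every closed convex semialgebraic subset of $\mathbb R^2$ has a second-order lift. With Lemma 5.3, this gives (2).

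For (3), let $x_0$ be a boundary point of an algebraic oval $K$, with local equation $g$. After replacing $g$ by $g+Ng^2$ for large $N$, its Hessian at $x_0$ is positive definite. Powers of rational linear forms span $\mathbb Q[x]$, so $g=\sum h_j(\ell_j)$ with $h_j\in\mathbb Q[t]$ and $\ell_j$ rational linear forms.

Choose rational numbers $\beta_j$ slightly smaller than $\frac12h_j''(\ell_j(x_0))$. Then each $h_j-\beta_jt^2$ is convex near $\ell_j(x_0)$. The form $\sum\beta_j\ell_j^2$ is positive definite, so it is a positive rational combination of squares of rational linear forms. Thus, on a small rational box $B$ around $x_0$, the function $g$ is a sum of convex one-variable polynomials evaluated at linear forms.

The truncated epigraphs of these polynomials are elementary by (2). Hence $K\cap B$ is elementary by Proposition 2.3. Finitely many boxes cover $\partial K$, and $K$ is the convex hull of the corresponding pieces. This proves Theorem 5.1. $\square$

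### 5.2 Boundaries that are nowhere algebraic

Consider the matrix
$$A=\begin{pmatrix}2&-1&-1\\-2&2&-1\\-1&-1&2\end{pmatrix}.$$
Its Weyl group is the $(3,3,4)$ triangle group. By Kac and Vinberg [KV], $\overline T$ is the cone over a compact convex plane region $\Omega$, and $W$ acts properly and cocompactly on the interior of $\Omega$. Since $W$ is hyperbolic, $\partial\Omega$ is strictly convex and of class $C^1$, and every $W$-orbit in it is dense [Be].

No arc of $\partial\Omega$ is of class $C^2$. If one were, the whole curve would be, and it would be a conic by Benzécri's theorem [Bz]. An invariant conic would make $A$ symmetrizable, whereas $a_{12}a_{23}a_{31}\ne a_{21}a_{32}a_{13}$.

**Corollary 5.4.** *For large $n$, some rational affine plane meets $\mathrm{NE}^1(\overline M_{0,n})$ in a compact convex region whose boundary is strictly convex and $C^1$, but is not $C^2$ on any arc.*

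In dimension three the same matrix gives a statement about the whole cone.

**Corollary 5.5.** *There is a smooth projective rational threefold $X$ such that the boundary of $\mathrm{NE}^1(X)$ is not contained in a countable union of real algebraic hypersurfaces. More precisely, a nonempty open subset of this boundary is an open piece of a cylinder over $\partial\overline T$.*

*Proof.* Take a general $a$. Blow up $(\mathbb P^1)^3$ outside the torus to obtain a smooth $X$ on which the six valuations $v_j^\pm$ are divisors $E_j^\pm$. Let $F_l$ be the other components of the complement of the torus.

The divisor of $x_k$ has coefficient $\pm b_{jk}$ along $E_j^\pm$, and $\det(b_{jk})=3$. So averaging the coefficients of $E_j^+$ and $E_j^-$ defines a surjection
$$\pi:\mathrm{NS}(X)_{\mathbb R}\to\mathbb R^3$$
whose kernel is spanned by the $F_l$. Moreover, every rational class has a representative supported off the torus in which these two coefficients are equal. By Proposition 4.2, $\pi(\mathrm{NE}^1(X))\subset\overline T$.

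For a large constant $N$, define a section of $\pi$ by
$$\iota(\lambda)=\sum_j\lambda_j(E_j^++E_j^-)+N\gamma(\lambda)\sum_lF_l.$$
A Laurent polynomial with exponents at most $e$ in absolute value has poles of order at most $Ne$ along the $F_l$. So Proposition 4.3 gives $\iota(\overline T)\subset\mathrm{NE}^1(X)$.

Therefore $\mathrm{NE}^1(X)$ coincides with $\pi^{-1}(\overline T)$ on the open set $\iota(\mathbb R^3)+\sum\mathbb R_{>0}F_l$. Suppose that this part of the boundary lay in countably many algebraic hypersurfaces. By Baire's theorem an open piece of it would lie in a single one, and $\partial\Omega$ would contain a smooth arc. $\square$

### 5.3 The topology of extremal rays

**Corollary 5.6.** *Let $W$ be an irreducible, non-elementary, word hyperbolic right-angled Coxeter group. For large $n$, the cone $\mathrm{NE}^1(\overline M_{0,n})$ has a section whose space of extremal rays is homeomorphic to the Gromov boundary of $W$.*

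*Proof.* For $i\neq j$, put $a_{ij}=0$ if the generators $i$ and $j$ commute, and $a_{ij}=-b$ otherwise. Choose the integer $b\ge3$ so that $A$ is invertible. We use two known results.

* The representation of $W$ on the span of the roots is projective Anosov [DGK, §8]. Its limit set $\Lambda$, the closure of the set of attracting eigenlines, is homeomorphic to the Gromov boundary. It consists of $A$-isotropic lines, no two of which are orthogonal.
* The cone $Z$ contains no smaller nonzero closed convex $W$-invariant cone [Dy].

Since $Z$ is closed, invariant and has interior points, each line of $\Lambda$ meets it in a ray. These rays span a closed invariant cone, so they span $Z$. The form $A$ is non-positive on $Z\times Z$ [K, Chapter 5]. Hence each of these rays is exposed by its orthogonal hyperplane, and they are exactly the extremal rays of $Z$. Now apply Theorem 5.1. $\square$

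For example, the graph product of five copies of $(\mathbb Z/2)^2$ along a pentagon is such a group, and its boundary is the Menger curve [Bo].
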